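\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=3.8cm,bottom=3.8cm,right=2.9cm,left=2.9cm,twoside=false]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Quasi-random orthogonal groups and the ABC problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the ABC problem of Klauck and Lim, three players hold matrices $a,b,c\in\SO(n)$ and must decide whether $abc=I$ or $abc=-I$. It is known that $O(\sqrt n)$ bits of communication suffice, while product mixing gives a lower bound of order $n^{1/3}$. Building on the treatment of quasi-random compact groups by Bardestani and Mallahi-Karai, we will establish a mixing inequality for partitions of $\SO(n)^3$ into boxes. It holds far beyond the range in which individual boxes mix, and it shows that $\Omega(\sqrt n/(\log n)^{3/2})$ bits are necessary. This determines the exponent of the problem.
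\end{abstract}
\maketitle

\section{Introduction}

For a compact group $G$, a product $A_1\times A_2\times A_3$ of Borel subsets of $G$ is called a box. Gowers~\cite{Gowers} discovered that if a finite group has no non-trivial representation of small degree, then every large box contains about the expected number of solutions of $abc=1$. Bardestani and Mallahi-Karai~\cite{BM} developed this principle for compact groups in two steps. They bound the degree of a representation from below by counting the root functions of an abelian subgroup in one orbit of its normalizer. They then convert large degrees into a mixing inequality, using the multiplicities of the singular values of a Hilbert--Schmidt operator. For $G=\SO(n)$, Ellis, Kindler, Lifshitz and Minzer~\cite{EKLM} added hypercontractivity to this scheme and proved that all boxes of measure at least $\exp(-c_0n^{1/3})$ mix, for a constant $c_0>0$. The exponent $1/3$ in their theorem is sharp.

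Such results lead to lower bounds in communication complexity, because a protocol divides its inputs into product sets. Examples are the work of Gowers and Viola~\cite{GV} on interleaved products, and that of Arunachalam, Girish and Lifshitz~\cite{AGL} on a two-party problem about four unitary matrices. For the Vector in Subspace problem, a mixing theorem of Klartag and Regev~\cite{KR} gave a lower bound of order $n^{1/3}$, and Wang~\cite{Wang} has recently obtained the true order $\sqrt n$.

This paper is about the problem attached to the equation $abc=1$ itself.

\begin{definition}
Let $n$ be even. In the ABC problem, each of three players sees one of the matrices $a,b,c\in\SO(n)$, and it is promised that $abc=I$ or $abc=-I$. The players share random coins and write bits on a common blackboard, in any number of rounds. We denote by $R(n)$ the least number of bits, in the worst case, of a protocol that finds the sign with probability at least $2/3$ on every such input.
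\end{definition}

\begin{remark}
As in~\cite{KR}, the messages are taken to be Borel functions of the inputs.
\end{remark}

Klauck and Lim~\cite{KL} introduced this problem. They solved it with $O(\log n)$ qubits, only one of which has to be clean, proved that $R(n)=O(\sqrt n)$, and asked for a matching lower bound. The best lower bound known to us is $R(n)=\Omega(n^{1/3})$, which follows from~\cite{EKLM}. Our first theorem shows that the correct exponent is $1/2$.

\begin{theorem}\label{communication}
There is an absolute constant $c_0>0$ such that for all large even $n$,
\[ R(n)\ge \frac{c_0\sqrt n}{(\log n)^{3/2}}. \]
In particular $R(n)=n^{1/2+o(1)}$.
\end{theorem}

This falls short of the upper bound by the factor $(\log n)^{3/2}$, which we have not been able to remove. Note that two-party lower bounds cannot be applied by merging two of the players. Someone who knows $ab=\pm c^{-1}$ only has to announce the sign of $x^Taby$ for shared random vectors $x,y$.

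Since individual boxes stop mixing at the exponent $1/3$, we have to consider all the boxes of a protocol together. Let $\mu$ be the normalized Haar measure on $\SO(n)$. For $u\in\SO(n)$, let $\nu_u$ be the distribution of $(a,b,(ab)^{-1}u)$, where $a$ and $b$ are independent and Haar distributed.

\begin{theorem}[Mixing inequality for partitions]\label{partition}
Let $n\ge4$ be even and $t\ge\log n$. Suppose that $\SO(n)^3$ is partitioned into at most $e^t$ boxes $B$. Then for every $u\in\SO(n)$,
\begin{equation}\label{main}
\sum_B\left|\nu_u(B)-\mu^3(B)\right|\le \frac{Ct(\log n)^{3/2}}{\sqrt n},
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

The next statement follows at once.

\begin{corollary}
In such a partition, the boxes for which $|\nu_u(B)-\mu^3(B)|>\delta\mu^3(B)$ have total measure at most $Ct(\log n)^{3/2}/(\delta\sqrt n)$.
\end{corollary}

The proof smooths the partition by the heat flow, in very short steps. Smoothing changes the number of solutions of $abc=I$. We cancel this change to first order with a third-order differential operator, which turns a smoothed partition into another one. The two ideas of~\cite{BM} control the error of each step: they show that the number of solutions is essentially a polynomial of low degree in the time. At the end all functions are nearly constant, and there is nothing left to estimate.

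Several other tools are borrowed. The grading of representations by level and the level inequality are from~\cite{EKLM}. Bounding derivatives by Markov's inequality is the polynomial method, as in~\cite{NS}. Lemma~\ref{blei} is a case of Blei's multilinear Grothendieck inequality~\cite{Blei}. The cancellation of an even moment over a complete partition was used for two parties by Wang~\cite{Wang}, and Section~\ref{moment} is a three-party relative of that idea.

The sections are arranged as follows. Section~\ref{prel} fixes the notation. In Section~\ref{roots} we count root functions, and in Section~\ref{short} we obtain the short-time estimates from the mixing inequality. Section~\ref{reverse} introduces the third-order operator, and Section~\ref{moment} bounds its effect on the Haar integral. Theorems~\ref{communication} and~\ref{partition} are proved in Section~\ref{proofs}.

\section{Preliminaries and Notations}\label{prel}

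From now on $G=\SO(n)$, where $n$ is even and larger than a suitable absolute constant. The letter $C$ stands for absolute constants that may change from line to line. We write $|X|$ for the Hilbert--Schmidt norm of an $n\times n$ matrix. For a bounded Borel function $\Psi$ on $G^3$ we put
\[ \Lambda(\Psi)=\int\Psi\,d\nu_I. \]

Let $E_\alpha$ run over the matrices $e_ie_j^T-e_je_i^T$ with $i<j$, and set $\kappa=(n-2)^{-1/2}$. We give $G$ the bi-invariant metric for which the $\kappa E_\alpha$ are orthonormal. The Killing form is $(n-2)\tr(XY)$, so the Ricci curvature equals $1/2$. The diameter is at most $3n$. Let $\Delta$ be the Laplacian and $P_s=e^{s\Delta}$. On $G^3$, the operator $P_s$ acts in all three variables. For a positive function $f$ on $G$, put
\[ \osc(f)=\log\frac{\sup f}{\inf f},\qquad \cL(f)=\sup\frac{|\nabla f|}{f}. \]

We need the following standard consequences of the curvature bound.

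\begin{proposition}[See \cite{BGL}, Chapters 3 and 5, and \cite{AS}]\label{curvature}
Let $f>0$ be smooth, and let $\Ent_s(f)=P_s(f\log f)-P_sf\log P_sf$. Then
\begin{equation}\label{local}
|\nabla P_sf|\le e^{-s/2}P_s|\nabla f|,\qquad
s\frac{|\nabla P_sf|^2}{P_sf}\le \Ent_s(f)\le sP_s\left(\frac{|\nabla f|^2}{f}\right).
\end{equation}
The lower bound for $\Ent_s(f)$ holds for all Borel $f>0$ with $\osc(f)<\infty$. Moreover, for every Lipschitz function $F$ and every $p\ge2$,
\begin{equation}\label{AS}
\Big\|F-\int F\,d\mu\Big\|_p\le C\sqrt p\,\big\||\nabla F|\big\|_p .
\end{equation}
\end{proposition}

It is convenient to replace partitions by a more flexible object.

\begin{definition}
A system $\cS$ is a countable family of triples $(f_\omega,g_\omega,h_\omega)$ of positive Borel functions on $G$, with signs $\varepsilon_\omega=\pm1$, such that
\[ \sum_\omega f_\omega(a)g_\omega(b)h_\omega(c)=1\qquad\text{for all }a,b,c\in G. \]
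Its output is $\Psi=\sum_\omega\varepsilon_\omega f_\omega\otimes g_\omega\otimes h_\omega$. It has depth at most $T$ if all its functions satisfy $\osc\le T$. All systems are assumed to have finite depth.
\end{definition}

Clearly $|\Psi|\le1$. Applying $P_s$ to every function gives a system $P_s\cS$ with output $P_s\Psi$ and no larger depth. The weights $W_\omega=\int f_\omega\int g_\omega\int h_\omega$ add up to $1$. If the depth is at most $T$, then each function, divided by its integral, is a probability density bounded by $e^T$.

We will twice use the identity
\begin{equation}\label{signs}
\frac14\sum_{\sigma_1\sigma_2\sigma_3=\pm1}(1+\sigma_1x)(1+\sigma_2y)(1+\sigma_3z)=1\pm xyz,
\end{equation}
where the sum runs over the four triples of signs with the given product.

\begin{lemma}\label{start}
Suppose that $G^3$ is partitioned into $N\le e^t$ boxes, and that $\Psi$ equals $1$ or $-1$ on each of them. Then there is a system of depth at most $t+\log n+2$ whose output differs from $\Psi$ by at most $C/n$ at every point.
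\end{lemma}

\begin{proof}
Let $\eta=e^{-t}/n$. To a box $A_1\times A_2\times A_3$ attach the functions $f=1_{A_1}+\eta$, $g=1_{A_2}+\eta$, $h=1_{A_3}+\eta$, with the sign of $\Psi$ on that box. Then
\[ f\otimes g\otimes h-1_{A_1}\otimes1_{A_2}\otimes1_{A_3}
=\eta\,(1\otimes g\otimes h+1_{A_1}\otimes1\otimes h+1_{A_1}\otimes1_{A_2}\otimes1). \]
Each of the three products on the right has the form $v_1\otimes v_2\otimes v_3$ with $0\le v_i\le2$. By~\eqref{signs}, the function $27-v_1\otimes v_2\otimes v_3$ is an average of four products of functions with values in $[1,5]$. Add all these triples to the family, with the coefficient $\eta/4$ and the sign $+1$. The sum of the family is now the constant $1+81N\eta$. Dividing by this constant gives the required system.
\end{proof}

\section{Root functions for the orthogonal groups}\label{roots}

Write $n=2m$. The irreducible representations $\rho$ of $G$ are indexed by their highest weights, which are the integer vectors with $\lambda_1\ge\dots\ge\lambda_{m-1}\ge|\lambda_m|$. The \emph{level} of $\rho$ is $|\rho|=\sum_i|\lambda_i|$, and its degree is denoted by $d_\rho$.

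A representation of level $d$ occurs in $(\mathbb{C}^n)^{\otimes d}$, so its matrix coefficients are polynomials of degree at most $d$ in the entries of $a\in G$. On these coefficients $-\Delta$ acts by the scalar
\begin{equation}\label{casimir}
\gamma_\rho=\kappa^2\sum_i\lambda_i(\lambda_i+n-2i),\qquad\text{and}\qquad 0\le\gamma_\rho\le2d\quad\text{if }d\le n-2.
\end{equation}

We bound degrees by the method of~\cite[Section 4]{BM}, with the maximal torus as the abelian subgroup. Its root functions are the weights of $\rho$. Bounds of the following kind also appear in~\cite{EKLM}.

\begin{lemma}\label{degree}
If $1\le d\le n/8$ and $|\rho|\ge d$, then $d_\rho\ge(n/d)^d$.
\end{lemma}

\begin{proof}
Choose $e\in\{d,d+1\}$ with $e\equiv|\rho|\pmod 2$, so that $e\le|\rho|$. Let $\chi=(1,\dots,1,0,\dots,0)$ have $e$ ones, and put $s_k=\sum_{i\le k}(\lambda_i-\chi_i)$. The coefficients of $\lambda-\chi$ in the basis of simple roots are $s_1,\dots,s_{m-2}$ and $(s_{m-1}\pm\lambda_m)/2$. They are integers by the choice of $e$.

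They are also non-negative. Indeed, $\lambda_1+\dots+\lambda_k\ge\min(k,|\rho|)$ for $k<m$. Furthermore, $s_{m-1}-|\lambda_m|$ equals $|\rho|-e$ if $\lambda_m=0$, and is at least $m-2-e$ otherwise. As $\chi$ is dominant, it is therefore a weight of $\rho$ (see~\cite[Section 21.3]{Humphreys}).

The normalizer of the torus permutes the root subspaces, and the orbit of $\chi$ has $2^e\binom me$ elements. Hence
\[ d_\rho\ge2^e\binom me\ge2^d\binom md\ge(n/d)^d. \qedhere \]
\end{proof}

\section{Mixing inequality and short-time estimates}\label{short}

For $f\in L^2(G)$ put $\hat f(\rho)=\int f\rho\,d\mu$. For a set $\Sigma$ of irreducible representations, put $\|f\|_\Sigma^2=\sum_{\rho\in\Sigma}d_\rho\|\hat f(\rho)\|_{HS}^2$. The Peter--Weyl theorem gives
\begin{equation}\label{fourier}
\Lambda(P_sf\otimes P_sg\otimes P_sh)=\sum_\rho e^{-3\gamma_\rho s}d_\rho\tr\big(\hat f(\rho)\hat g(\rho)\hat h(\rho)\big).
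\end{equation}
We use the mixing inequality~\cite[Theorem 3]{BM} on one part of the spectrum at a time.

\begin{lemma}\label{mixing}
If $d_\rho\ge M$ for all $\rho\in\Sigma$, then
\[ \sum_{\rho\in\Sigma}d_\rho\big|\tr\big(\hat f(\rho)\hat g(\rho)\hat h(\rho)\big)\big|\le M^{-1/2}\|f\|_\Sigma\|g\|_\Sigma\|h\|_\Sigma. \]
\end{lemma}

\begin{proof}
In the square of the Hilbert--Schmidt norm $\|f\|_\Sigma$, each squared singular value of $\hat f(\rho)$ is counted $d_\rho$ times. So $\|\hat f(\rho)\|_{op}\le M^{-1/2}\|f\|_\Sigma$ for $\rho\in\Sigma$. Now apply the Cauchy--Schwarz inequality to the other two factors.
\end{proof}

Let $f^{\le d}$ be the orthogonal projection of $f$ onto the polynomials of degree at most $d$.

\begin{theorem}[See \cite{EKLM}, Theorem 1.5]\label{level}
There is an absolute constant $c_1\in(0,1)$ such that if $A\subseteq G$ has measure $e^{-T}$ with $T\le c_1\sqrt n$, then $\|(1_A)^{\le d}\|_2^2\le e^{-2T}(CT/d)^d$ for $1\le d\le T$.
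\end{theorem}

It follows that every probability density $f\le e^T$ satisfies
\begin{equation}\label{leveld}
\|f^{\le d}\|_2\le(CT/d)^{d/2}\qquad(1\le d\le T).
\end{equation}
To see this, let $A$ be a set of measure $e^{-T}$ on which $f^{\le d}$ takes its largest values. Then $\|f^{\le d}\|_2^2=\langle f,f^{\le d}\rangle\le e^T\langle1_A,f^{\le d}\rangle$.

\begin{proposition}\label{markov}
Let $T$ be an integer with $\log n\le T\le c_1\sqrt n$, and put $\theta=T^{3/2}/\sqrt n+\log n$. Let $\Psi$ be the output of a system of depth at most $T$, and let $\phi(s)=\Lambda(P_s\Psi)$. Then for $0<s\le1$,
\begin{align*}
|\phi(s)-\phi(0)|&\le C\theta^2s+2n^{-3},\\
|\phi(s)-s\phi'(s)-\phi(0)|&\le C\theta^4s^2+2n^{-3}.
\end{align*}
\end{proposition}

\begin{proof}
Summing~\eqref{fourier} over the system, we get $\phi(s)=\sum_\rho\beta_\rho e^{-3\gamma_\rho s}$ for certain coefficients $\beta_\rho$. Apply Lemmas~\ref{degree} and~\ref{mixing} and inequality~\eqref{leveld} to each normalized triple, and average with the weights $W_\omega$. For $1\le d\le T$ this gives
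\[ \sum_{|\rho|=d}|\beta_\rho|\le\left(\frac dn\right)^{d/2}\left(\frac{CT}{d}\right)^{3d/2}\le\left(\frac{C_1\theta}{d}\right)^d, \]
with an absolute constant $C_1$. A density bounded by $e^T$ has $L^2$ norm at most $e^{T/2}$, so in the same way
\[ \sum_{|\rho|>T}|\beta_\rho|\le(T/n)^{T/2}e^{3T/2}\le n^{-3}. \]
Let $D=\lceil\max(2C_1,5)\,\theta\rceil$. Then
\[ \sum_{|\rho|>D}|\beta_\rho|\le2^{-D}+n^{-3}\le2n^{-3},\qquad \sum_\rho|\beta_\rho|\le2e^{C_1\theta}. \]

Let $\phi_0$ be the part of $\phi$ that comes from the levels at most $D$. Since $|\phi|\le1$, we have $|\phi_0|\le2$ on $[0,1]$. By~\eqref{casimir}, $|\phi_0^{(j)}(s)|\le2e^{C_1\theta}(6D)^j$ for all $j\ge0$ and $s\ge0$. Hence the Taylor polynomial $q$ of $\phi_0$ at $0$, of degree $CD$ with $C$ large enough, approximates $\phi_0$, $\phi_0'$ and $\phi_0''$ to within $1$ on $[0,1]$.

Markov's inequality states that $\max_{[0,1]}|q'|\le2(\deg q)^2\max_{[0,1]}|q|$. Applying it twice, we obtain $|\phi_0'|\le C\theta^2$ and $|\phi_0''|\le C\theta^4$ on $[0,1]$. This proves both estimates for $\phi_0$. The levels above $D$ contribute at most $2n^{-3}$, because $|e^{-x}-1|\le1$ and $|(1+x)e^{-x}-1|\le1$ for $x\ge0$.
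\end{proof}

\section{Reversing the heat flow}\label{reverse}

\subsection{A third-order operator}
For a smooth function $f$ on $G$, define the matrix-valued function
\[ Df(a)=\sum_\alpha\frac{d}{ds}f(e^{s\kappa E_\alpha}a)\Big|_{s=0}E_\alpha a. \]
This is $\kappa^{-1}$ times the gradient of $f$, regarded as a tangent matrix at $a$. Thus $|Df|=\sqrt2\,|\nabla f|$. Let $\cQ$ be the differential operator on $G^3$ determined by
\[ \cQ(f\otimes g\otimes h)(a,b,c)=3\kappa\tr\big(Df(a)\,Dg(b)\,Dh(c)\big). \]
It annihilates the constants.

\begin{lemma}\label{identity}
For the output $\Psi$ of a system and $s>0$, we have $\frac{d}{ds}\Lambda(P_s\Psi)=-\Lambda(\cQ P_s\Psi)$.
\end{lemma}

\begin{proof}
By cyclic symmetry, it suffices to prove that for smooth $f,g,h$,
\begin{equation}\label{cubic}
\kappa\,\Lambda\big(\tr(Df\,Dg\,Dh)\big)=-\Lambda(\Delta f\otimes g\otimes h).
\end{equation}
Write $a=xy^{-1}$, $b=yz^{-1}$, $c=zx^{-1}$, where $x,y,z$ are independent and Haar distributed. Then $(a,b,c)$ has distribution $\nu_I$. Regard $f,g,h$ as functions of $(x,y,z)$. Let $X_\alpha$ be differentiation along $x\mapsto xe^{sE_\alpha}$, and define $Y_\alpha$ and $Z_\alpha$ likewise. We have $x^{-1}Df(a)y=\kappa\sum_\alpha(X_\alpha f)E_\alpha$, and similarly for $g$ and $h$. Moreover $X_\alpha f=-Y_\alpha f$ and $X_\alpha h=-Z_\alpha h$.

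Write $[E_\alpha,E_\beta]=\sum_\gamma c_{\alpha\beta\gamma}E_\gamma$. The constants $c_{\alpha\beta\gamma}$ are antisymmetric in all indices, and
\[ \tr(E_\alpha E_\beta E_\gamma)=-c_{\alpha\beta\gamma},\qquad \sum_{\alpha,\beta}c_{\alpha\beta\gamma}c_{\alpha\beta\delta}=2(n-2)\delta_{\gamma\delta}. \]
The second relation gives $\sum_{\alpha,\beta}c_{\alpha\beta\gamma}Y_\beta Y_\alpha=-(n-2)Y_\gamma$. Now integrate by parts, first in $y$, on which $h$ does not depend, and then in $x$, on which $g$ does not depend:
\begin{align*}
\kappa^{-3}\Lambda\big(\tr(Df\,Dg\,Dh)\big)
&=\sum c_{\alpha\beta\gamma}\int(Y_\alpha f)(Y_\beta g)(Z_\gamma h)
=-\sum c_{\alpha\beta\gamma}\int(Y_\beta Y_\alpha f)\,g\,(Z_\gamma h)\\
&=(n-2)\sum_\gamma\int(X_\gamma f)\,g\,(X_\gamma h)
=-(n-2)\sum_\gamma\int(X_\gamma^2f)\,gh .
\end{align*}
Since $\sum_\gamma X_\gamma^2f=\kappa^{-2}\Delta f$ and $n-2=\kappa^{-2}$, this is~\eqref{cubic}.
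\end{proof}

\subsection{Refining a system}
We will show that a small multiple of $\cQ$ can be added to the identity without leaving the class of systems. We include a proof of the case of Blei's inequality that is needed.

\begin{lemma}[cf.~\cite{Blei}]\label{blei}
There are numbers $q_j>0$ with $\sum_jq_j\le2\cdot18^3$, and continuous functions $\xi_j,\eta_j,\zeta_j$ with values in $[-1,1]$, such that for all real $n\times n$ matrices with $|X|,|Y|,|Z|\le1$,
\[ \tr(XYZ)=\sum_jq_j\,\xi_j(X)\eta_j(Y)\zeta_j(Z). \]
\end{lemma}

\begin{proof}
We argue with matrices of arbitrary compatible sizes. Let $x,y,z$ be independent uniform sign vectors, and put $\xi=x^TXy$, $\eta=y^TYz$, $\zeta=z^TZx$. Then $\EE\,\xi\eta\zeta=\tr(XYZ)$. Also $\EE\xi^2\le1$, and $\EE\xi^4\le9$ by two applications of Khintchine's inequality. If $\bar\xi$ is the truncation of $\xi$ to $[-18,18]$, then $\|\xi-\bar\xi\|_2\le\|\xi^2\|_2/18\le1/6$. The same holds for $\eta$ and $\zeta$. We have
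\[ \tr(XYZ)=\EE\,\bar\xi\bar\eta\bar\zeta+\EE(\xi-\bar\xi)\eta\zeta+\EE\,\bar\xi(\eta-\bar\eta)\zeta+\EE\,\bar\xi\bar\eta(\zeta-\bar\zeta). \]
The first term has the required form, with total weight $18^3$. Each other term equals $\frac16\tr(X'Y'Z')$, where $X',Y',Z'$ are the matrices of integral operators whose kernels are functions of $(x,y)$, $(y,z)$ and $(z,x)$. They have Hilbert--Schmidt norm at most $1$, and they are continuous functions of $X$, $Y$ and $Z$ respectively. Apply the same decomposition to these three traces, and continue. After $k$ rounds the remainder is at most $2^{-k}$, and the total weight is at most $18^3\sum_{i<k}2^{-i}$.
\end{proof}

\begin{proposition}\label{refine}
There is an absolute constant $C_2$ with the following property. Let $\cS$ be a system with output $\Psi$, let $s>0$, and suppose that $\cL(f)\le L$ for all functions $f$ of $P_s\cS$. If $r>0$ and $C_2r\kappa L^3\le1$, then $(1+r\cQ)P_s\Psi$ is the output of a system. Each function of this system has the form $wf$, where $f$ is a function of $P_s\cS$ and $\osc(w)\le1$.
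\end{proposition}

\begin{proof}
We may assume $L>0$. Let $(f,g,h)$ be a triple of $P_s\cS$. Apply Lemma~\ref{blei} to $X=Df/(\sqrt2Lf)$, $Y=Dg/(\sqrt2Lg)$ and $Z=Dh/(\sqrt2Lh)$. With $q=\sum_jq_j$ and $\delta^3=3r\kappa(\sqrt2L)^3q$, we obtain
\[ (1+r\cQ)(f\otimes g\otimes h)=(f\otimes g\otimes h)\sum_j\frac{q_j}{q}\big(1+\delta^3\xi_j(X)\eta_j(Y)\zeta_j(Z)\big). \]
For suitable $C_2$ we have $\delta\le1/3$. By~\eqref{signs}, the right side is a convex combination of the products
\[ f\,(1+\sigma_1\delta\xi_j(X))\otimes g\,(1+\sigma_2\delta\eta_j(Y))\otimes h\,(1+\sigma_3\delta\zeta_j(Z)), \]
and the new factors lie in $[2/3,4/3]$. Replace $(f,g,h)$ by these triples, absorbing the coefficients into the first function and keeping the sign.

The operator $\cQ P_s$ has a smooth kernel, so it commutes with summation over $\cS$. Hence the new family has sum $(1+r\cQ)P_s1=1$ and output $(1+r\cQ)P_s\Psi$.
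\end{proof}

\subsection{Gradient bounds}
The factors $w$ may be rough, so we need to know how quickly the heat flow repairs them.

\begin{lemma}\label{gradient}
Let $f>0$ be smooth and let $w>0$ be Borel, with $\cL(f)\le L$ and $\osc(w)\le\tau$. Then
\[ \cL(P_s(wf))\le e^{-s/4}\big(L+\sqrt{2\tau/s}\big). \]
\end{lemma}

\begin{proof}
Fix a point of $G$. In this proof, norms are taken with respect to the heat kernel measure at time $s$ centred at that point. By the upper bound for the entropy in~\eqref{local},
\[ \frac{d}{dp}\log\|f\|_p=\frac{\Ent_s(f^p)}{p^2P_s(f^p)}\le sL^2. \]
For $F=wf$ and $p>1$, it follows that $\log(\|F\|_p/\|F\|_1)\le(p-1)sL^2+\tau$. The lower bound for the entropy and Jensen's inequality now give
\[ s|\nabla\log P_sF|^2\le\frac{\Ent_s(F)}{P_sF}\le\frac{p}{p-1}\log\frac{\|F\|_p}{\|F\|_1}\le psL^2+\frac{p\tau}{p-1}. \]
Optimizing in $p$ yields $\cL(P_sF)\le L+\sqrt{\tau/s}$. Use this for the first half of the time interval. For the second half, the first inequality in~\eqref{local} contributes the factor $e^{-s/4}$.
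\end{proof}

\begin{lemma}\label{dyadic}
Let $1/n\le\eps\le1$. Put $F_i=1$ for $i<0$ and $F_i=w_iP_\eps F_{i-1}$ for $i\ge0$, where $\osc(w_i)\le z_i$. Suppose that $z_0=T$ and $0\le z_i\le1$ for $i\ge1$. Then for every $k>T$,
\[ \cL(P_\eps F_{k-1})^3\le C\eps^{-3/2}(\log n)^2\sum_{0\le i<k}z_i\,\frac{e^{-(k-i)\eps/16}}{k-i}. \]
\end{lemma}

\begin{proof}
Put $z_i=0$ for $i<0$. For $j\ge0$ define
\[ U_j=P_{2^{j-1}\eps}F_{k-2^j},\qquad x_j=2^{-j}\sum_{2^j\le k-i<2^{j+1}}z_i,\qquad y_j=e^{-2^j\eps/8}. \]
Since $k>T$, we have $x_j\le3$. Also $\sum_jy_j\le C\log n$.

The heat flow preserves inequalities between functions, so $\osc(F_{k-2^j}/U_{j+1})\le2^jx_j$. Lemma~\ref{gradient} therefore gives
\[ \cL(U_j)\le y_j\big(\cL(U_{j+1})+2\sqrt{x_j/\eps}\big). \]
As $U_j=1$ for large $j$, we obtain
\[ \cL(P_\eps F_{k-1})\le\cL(U_0)\le2\eps^{-1/2}\sum_jy_j\sqrt{x_j}. \]
By H\"older's inequality, the cube of the last sum is at most
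\[ \Big(\sum_jy_j\Big)^2\sum_jy_jx_j^{3/2}\le C(\log n)^2\sum_jy_jx_j. \]
Finally, $2^{-j}y_j\le2e^{-l\eps/16}/l$ whenever $2^j\le l<2^{j+1}$.
\end{proof}

\section{A second moment estimate}\label{moment}

Regard $X(a)=\sqrt n\,a$ as a vector in the Euclidean space of $n\times n$ matrices. The map $X$ is $2$-Lipschitz, it has mean zero, and $\int X\otimes X\,d\mu=\Id$. For a probability density $f$, put
\[ m_f=\int fX\,d\mu,\qquad A_f=\int f\,(X\otimes X-\Id)\,d\mu. \]
We view $A_f$ as a symmetric operator on the space of matrices.

\begin{lemma}\label{split}
Let $T\ge2$ be an integer, and let $f\le e^T$ be a probability density. Then $A_f=\Pi_f+K_f$, where $\Pi_f$ and $K_f$ are symmetric and
\[ \Pi_f\succeq m_f\otimes m_f,\qquad \tr\Pi_f\le CT,\qquad \|K_f\|_{op}\le C,\qquad \|K_f\|_{HS}\le C\sqrt T. \]
\end{lemma}

\begin{proof}
H\"older's inequality gives $\int f|F|\,d\mu\le e\|F\|_T$ for every $F$. Taking $F=\langle m_f,X\rangle$ and using~\eqref{AS}, we find that $|m_f|^2\le CT$.

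Next let $K$ be symmetric, and take $F=\langle KX,X\rangle-\tr K$. Then $|\nabla F|\le4|KX|$. The function $|KX|$ has $L^2$ norm $\|K\|_{HS}$ and Lipschitz constant at most $2\|K\|_{op}$. Two applications of~\eqref{AS} give
\begin{equation}\label{HW}
\langle K,A_f\rangle\le C\big(\sqrt T\,\|K\|_{HS}+T\|K\|_{op}\big).
\end{equation}

The operator $V=A_f-m_f\otimes m_f$ is a covariance operator minus the identity, so $V\succeq-\Id$. Let $V'$ be the part of its spectral decomposition that belongs to its $T$ largest positive eigenvalues, or to all the positive ones if there are fewer. Put $K_f=V-V'$ and $\Pi_f=m_f\otimes m_f+V'$.

Applying~\eqref{HW} to the projection onto the range of $V'$ gives $\tr V'\le CT$. Hence all eigenvalues of $K_f$ lie in $[-1,C]$. Applying~\eqref{HW} to $K_f$ gives
\[ \|K_f\|_{HS}^2=\langle K_f,V\rangle\le\langle K_f,A_f\rangle+|m_f|^2\le C\sqrt T\,\|K_f\|_{HS}+CT, \]
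which proves the last bound.
\end{proof}

\begin{proposition}\label{drift}
Let $T\ge2$ be an integer, and let $\Psi$ be the output of a system $\cS$ of depth at most $T$. Then for every $s>0$,
\[ \Big|\int\cQ P_s\Psi\,d\mu^3\Big|\le\frac{CT}{\sqrt n}. \]
\end{proposition}

\begin{proof}
Let $(f,g,h)$ run over the triples of $P_s\cS$, normalized to be probability densities, and let $\EE$ denote the average with the weights $W_\omega$. Since $\sum_\alpha E_\alpha^2=-(n-1)I$, integration by parts gives $\int Df\,d\mu=\kappa(n-1)n^{-1/2}m_f$. The integral in the statement is thus at most $C\kappa\,\EE|\tr(m_fm_gm_h)|$ in absolute value. So it suffices to show that
\begin{equation}\label{second}
\EE\,\big(\tr(m_fm_gm_h)\big)^2\le CT^2.
\end{equation}

For symmetric operators on the space of matrices, define
\[ \cT(A,A',A'')=\sum A_{ij,i'j'}\,A'_{jk,j'k'}\,A''_{ki,k'i'}. \]
This form is trilinear and cyclically symmetric, and $\cT(x\otimes x,y\otimes y,z\otimes z)=(\tr xyz)^2$. The functions of a system add up to $1$, and $X\otimes X-\Id$ has mean zero. Therefore
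\begin{equation}\label{zero}
\EE\,\cT(A_f,A_g,A_h)=0.
\end{equation}
Expand $\cT(A_f,A_g,A_h)$ into eight terms by Lemma~\ref{split}. We distinguish three cases.

\smallskip\noindent
{\it Case I: no factor $K$.} The form $\cT$ is non-negative on positive semidefinite operators, so $\cT(\Pi_f,\Pi_g,\Pi_h)\ge(\tr(m_fm_gm_h))^2$.

\smallskip\noindent
{\it Case II: one factor $K$.} We have
\[ |\cT(x\otimes x,y\otimes y,K)|=|\langle K(xy)^T,(xy)^T\rangle|\le\|K\|_{op}|x|^2|y|^2. \]
By the spectral theorem, $|\cT(\Pi_f,\Pi_g,K_h)|\le\|K_h\|_{op}\tr\Pi_f\tr\Pi_g\le CT^2$. The other two terms are handled in the same way.

\smallskip\noindent
{\it Case III: at least two factors $K$.} After regrouping the indices as $ii'$, $jj'$ and $kk'$, the form $\cT$ is the trace of a product of three matrices. It is thus bounded by the product of the three Hilbert--Schmidt norms. As $\|\Pi_f\|_{HS}\le\tr\Pi_f\le CT$, these terms are also at most $CT^2$ in absolute value.

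\smallskip
We conclude that $\cT(A_f,A_g,A_h)\ge(\tr(m_fm_gm_h))^2-CT^2$. Together with~\eqref{zero}, this gives~\eqref{second}.
\end{proof}

\section{Lower bounds for the ABC problem}\label{proofs}

Refining after every heat step would make the depth grow too quickly. We will instead refine at random times, with a probability that rises after each refinement, as in a self-exciting point process~\cite{Hawkes}.

\begin{proof}[Proof of Theorem~\ref{partition}:]
Translating the third factor of each box, we may assume that $u=I$. The left side of~\eqref{main} is at most $2$, so we may also assume that $n$ is large and $t(\log n)^{3/2}\le\sqrt n$. Write
\[ \delta(\Psi)=\Lambda(\Psi)-\int\Psi\,d\mu^3. \]
The left side of~\eqref{main} equals $\delta(\Psi)$ for a function $\Psi$ that is $1$ or $-1$ on each box. Let $T=\lceil t+3\log n\rceil\le5t$. By Lemma~\ref{start}, it suffices to bound $|\delta(\Psi_0)|$, where $\Psi_0$ is the output of a system $\cS_0$ of depth at most $T$.

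Let $C_3\ge64$ be a large absolute constant, to be fixed below, and put
\[ \eps=C_3\kappa^2(\log n)^6,\qquad \pi(l)=\frac{e^{-l\eps/16}}{4l\log n}\quad(l\ge1). \]
Since $64/n\le\eps\le1$, we have
\begin{equation}\label{kernel}
\sum_{l\ge1}\pi(l)e^{l\eps/32}=\frac{-\log(1-e^{-\eps/32})}{4\log n}\le\frac14.
\end{equation}
Choose an even integer $M$ with $128\log n\le M\eps\le130\log n$. Note that $2T\le M\le n$ and $T\eps\le1$.

\smallskip\noindent
{\it Step 1: the random times.} Put $z_0=T$ and $z_1=\dots=z_T=0$. For $T<k\le M$, given the earlier values, let $z_k=1$ with probability
\[ p_k=\sum_{0\le i<k}\pi(k-i)z_i, \]
and let $z_k=0$ otherwise. This makes sense, because $0<p_k\le1/4+T\pi(k)\le1$.

Let $N=z_1+\dots+z_M$. By~\eqref{kernel}, $\sum_kp_k\le(T+N)/4$. Given the past, $2^{z_k}e^{-p_k}$ has mean $(1+p_k)e^{-p_k}\le1$. It follows that $\EE\,e^{(\log2-1/4)N}\le e^{T/4}$, and so
\begin{equation}\label{few}
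\Pr(N\ge3T)\le e^{-T}\le n^{-3}.
\end{equation}
Similarly, $Y=\EE\sum_{k=1}^Mz_ke^{k\eps/32}$ satisfies $Y\le(T+Y)/4$ by~\eqref{kernel}. Hence $Y\le T$, and
\begin{equation}\label{late}
\Pr(z_k=1\text{ for some }k>M/2)\le Te^{-M\eps/64}\le1/n.
\end{equation}

\smallskip\noindent
{\it Step 2: the systems.} We define random systems $\cS_k$, with outputs $\Psi_k$, for $1\le k\le M$. If $z_k=0$, let $\cS_k=P_\eps\cS_{k-1}$. If $z_k=1$, let $\cS_k$ be the system given by Proposition~\ref{refine} for $\cS_{k-1}$, with $s=\eps$ and $r=\eps/p_k$.

We must check the hypothesis of that proposition. By induction, every function of $\cS_{k-1}$ has the form $F_{k-1}$ of Lemma~\ref{dyadic}. So all functions of $P_\eps\cS_{k-1}$ satisfy $\cL\le L$, where
\[ L^3=C\eps^{-3/2}(\log n)^3p_k. \]
Consequently $r\kappa L^3=C\kappa\eps^{-1/2}(\log n)^3=C/\sqrt{C_3}$. We now fix $C_3$ so that this is at most $1/C_2$.

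The depth of $\cS_k$ is at most $T+z_1+\dots+z_k$. By the choice of $r$, for $k>T$ we have
\begin{equation}\label{mean}
\EE(\Psi_k\mid z_1,\dots,z_{k-1})=(1+\eps\cQ)P_\eps\Psi_{k-1}.
\end{equation}

\smallskip\noindent
{\it Step 3: the errors.} Let $\theta=T^{3/2}/\sqrt n+\log n$. Our assumption on $t$ ensures that $4T\le c_1\sqrt n$. Since $\Psi_T=P_{T\eps}\Psi_0$ and the heat flow preserves integrals, Proposition~\ref{markov} gives
\[ |\delta(\Psi_T)-\delta(\Psi_0)|\le C\theta^2T\eps+2n^{-3}. \]

Now let $k>T$, condition on $z_1,\dots,z_{k-1}$, and put $\phi(s)=\Lambda(P_s\Psi_{k-1})$. By~\eqref{mean} and Lemma~\ref{identity}, the conditional mean of $\delta(\Psi_k)-\delta(\Psi_{k-1})$ is
\[ \big(\phi(\eps)-\eps\phi'(\eps)-\phi(0)\big)-\eps\int\cQ P_\eps\Psi_{k-1}\,d\mu^3. \]
If $\cS_{k-1}$ has depth at most $4T$, we bound the two terms by Propositions~\ref{markov} and~\ref{drift}. By~\eqref{few}, the contrary event has probability at most $n^{-3}$, and on it we use $|\delta|\le2$. Thus
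\[ |\EE\,\delta(\Psi_k)-\EE\,\delta(\Psi_{k-1})|\le C\big(\theta^4\eps^2+\eps T/\sqrt n+n^{-3}\big). \]

Finally, suppose that neither of the events in~\eqref{few} and~\eqref{late} occurs. Then $\cS_M=P_{M\eps/2}\cS_{M/2}$, and $\cS_{M/2}$ has depth at most $4T$. By Lemma~\ref{gradient} with $f=1$, all functions of $\cS_M$ satisfy $\cL\le n^{-15}$. As the diameter of $G$ is at most $3n$, each of them is constant up to a factor $1+Cn^{-14}$. Any two values of $\Psi_M$ then differ by at most $Cn^{-14}$. It follows that $|\EE\,\delta(\Psi_M)|\le C/n$.

Adding up these estimates, and using $M\eps\le130\log n$ and $M\le n$, we arrive at
\[ |\delta(\Psi_0)|\le C\Big(\theta^2T\eps+\theta^4\eps\log n+\frac{T\log n}{\sqrt n}+\frac1n\Big). \]
Put $x=T(\log n)^{3/2}/\sqrt n$, so that $x\le5$. Then
\[ \theta^2T\eps\le C\Big(x^4+\frac{T(\log n)^8}{n}\Big),\qquad \theta^4\eps\log n\le C\Big(x^6+\frac{(\log n)^{11}}{n}\Big). \]
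Every term is therefore at most $Cx$, and~\eqref{main} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{communication}:]
Take a protocol that uses $R(n)$ bits, and let the answer be written as one additional bit. The probabilities that it answers $+1$ under $\nu_I$ and under $\nu_{-I}$ differ by at least $1/3$. By averaging, we can fix all the coins so that this remains true. The transcripts of the resulting protocol partition $G^3$ into at most $2^{R(n)+1}$ boxes, and the answer is constant on each of them. Apply Theorem~\ref{partition} with $u=I$ and with $u=-I$, taking $t=\max(R(n)+1,\log n)$. This gives
\[ \frac13\le\sum_B|\nu_I(B)-\nu_{-I}(B)|\le\frac{2Ct(\log n)^{3/2}}{\sqrt n}. \]
For large $n$ this rules out $t=\log n$, and the lower bound follows. The upper bound $R(n)=O(\sqrt n)$ of~\cite{KL} then gives $R(n)=n^{1/2+o(1)}$.
\end{proof}

\begin{remark}
The protocol of Klauck and Lim also shows that the left side of~\eqref{main} need not be small once $t$ is a large multiple of $\sqrt n$. So the range of Theorem~\ref{partition} is optimal up to the logarithmic factor. That factor comes mainly from the sum over dyadic scales in Lemma~\ref{dyadic}.
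\end{remark}

\end{document}
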